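# Critical order, algebraic tails and the limits of universality for a passive scalar with power-law forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a passive scalar advected by the Kraichnan velocity field and stirred by a random forcing with spectrum $k^{\beta-1}$. Structure functions of every real order are determined up to constant factors, in every dimension $d\ge2$, for every velocity exponent $0<\xi<2$, and without perturbation theory. Scaling is dimensional below a finite critical order $p_c(\beta)$, carries exactly one logarithm at $p_c$, and is anomalous and universal above it. The forcing-dominated regime does not end at $\beta=0$, as had been proposed, but at a strictly negative slope. In this regime there is a scale-invariant stationary state, whose increment PDF decays as $|x|^{-1-p_c}$. We also show that, for steeper spectra, scaling stays dimensional at all orders until the variance itself diverges in the ultraviolet.

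## 1. Introduction

Small-scale fluctuations in turbulent systems are intermittent, and their scaling exponents are believed not to depend on the stirring [1]. The reason is best understood for a passive scalar in the Kraichnan velocity field [2]. There, anomalous scaling is carried by zero modes of the multi-particle operators, which do not involve the forcing [3]. Their exponents have been computed in perturbation theory [4–6].

Rigorous results are more limited. The flow at zero diffusivity has been constructed [7], and anomalous dissipation and second-order regularity are well understood [8–11]. For higher moments, a sharp regularity threshold is known for the unforced problem [12], but it gives no information on stationary states. Anomalous exponents have recently been established, to leading order in a small parameter, for steady self-similar flows [13].

A direct test of universality is to stir at all scales, with a forcing spectrum $k^{\beta-1}$. This device goes back to renormalisation group studies of the Navier–Stokes equations [14]. For the passive scalar it was examined by Biferale, Cencini, Lanotte, Sbragaglia and Toschi [15], who proposed two regimes on the basis of zero-mode arguments and simulations. For $\beta<0$, exponents of all orders should be those of a large-scale forcing. For $\beta>0$, low orders should scale dimensionally and high orders anomalously. They left open the logarithmic corrections at $\beta=0$, and the possible role, at large $\beta$, of zero modes that explode at small scales. Later work treated the second-order spectra [16]. We know of no proof of this scenario beyond second order.

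The aim of this paper is to solve the problem in the Kraichnan model. We find three regimes.

- *Forcing-subleading* regime, $\beta<\beta_*$: all orders are universal. The threshold $\beta_*$ is strictly negative, so the criterion $\beta<0$ fails for absolute moments of low order.
- *Mixed* regime, $\beta_*<\beta<2-\xi$: there is a finite critical order $p_c$, which is also the tail index of a self-similar stationary state.
- *Forcing-dominated* regime, $2-\xi<\beta<d+2-\xi$: all orders scale dimensionally, and the tails are at most exponential.

The proof treats the difference of two particle clouds as a multiplicative process across scales. This viewpoint is related to the Perron–Frobenius description of intermittency [17,18]. The techniques are adapted from the theory of random recursions and matrix products [19–21].

Section 2 defines the model and states the results. Section 3 studies the particle clouds and proves the properties of the anomalous exponents that we need. Section 4 treats the forced problem, including a partial extension to other velocity fields. Conclusions are drawn in Section 5.

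## 2. Linear dynamics: the model and its scaling regimes

### 2.1. Statement of the results

We consider the stationary state of
$$\partial_t\theta+v\cdot\nabla\theta=\kappa\Delta\theta+f \tag{1}$$
in $\mathbb R^d$, $d\ge2$, in the limit $\kappa\to0$. The velocity is Gaussian and white in time, with spectral density proportional to $|k|^{-d-\xi}(I-\hat k\otimes\hat k)$, where $0<\xi<2$. The forcing is Gaussian, white in time and independent of $v$, with spectral density
$$F(k)=|k|^{\beta-d}\,\mathbf 1_{|k|\ge1/L}. \tag{2}$$
By a *large-scale forcing* we mean instead $F(k)=L^d\chi(Lk)$, where $\chi\ge0$ is radial, continuous, rapidly decaying and not identically zero. We set
$$\gamma=2-\xi,\qquad h=\frac{\gamma-\beta}{2},\qquad S_p(r)=\mathbb E|\theta(x)-\theta(y)|^p,\quad r=|x-y| .$$
Dimensional analysis predicts $S_p\sim r^{ph}$. The symbol $\asymp$ means that the ratio of the two sides lies between two positive constants.

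**Theorem 1.** There is a concave, nondecreasing function $\zeta_p$, $p>0$, depending only on $d$ and $\xi$, such that $S_p(r)=r^{\zeta_p+o(1)}$ as $r\to0$ for every large-scale forcing. The threshold
$$\beta_*=\gamma-2\lim_{p\to0}\zeta_p/p$$
satisfies $-2\le\beta_*<0$, and $\beta_*\ge-\xi$ if $d\ge3$. For the forcing (2) with $-2<\beta<\gamma$, and for $r/L$ small enough, the following holds.

(i) If $\beta<\beta_*$, then $S_p(r)\asymp L^{ph}(r/L)^{\zeta_p}$ for every $p>0$.

(ii) If $\beta>\beta_*$, the equation $\zeta_p=ph$ has exactly one positive root $p_c(\beta)$, and
$$
S_p(r)\asymp
\begin{cases}
r^{ph}, & p<p_c,\\
r^{ph}\log(L/r), & p=p_c,\\
L^{ph}(r/L)^{\zeta_p}, & p>p_c .
\end{cases} \tag{3}
$$
The function $p_c(\beta)$ is continuous and increasing, and $p_c(0)=2$. For $\beta\ge0$,
$$\gamma/h\le p_c\le C h^{-1}\log(2+h^{-1}). \tag{4}$$

(iii) If $\beta>\beta_*$, the law of $(\theta(x)-\theta(y))/r^h$ converges as $L\to\infty$ to a law independent of $r$. Its PDF satisfies
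$$P(x)\asymp|x|^{-1-p_c},\qquad |x|\ge1. \tag{5}$$

Thus, for $\beta_*<\beta<0$, moments of order $p<p_c<2$ have exponents fixed by the forcing, although the energy input is concentrated at large scales. The self-similar state then has infinite variance. At $\beta=0$ the logarithm appears only at $p=2$, and the PDF decays as $|x|^{-3}$.

For $\beta>\gamma$ the scalar is a distribution. We then consider $\theta_r=r^{-d}\int\theta(z)\varphi(z/r)\,dz$, with $0\ne\varphi\in L^1\cap L^2$.

**Theorem 2.** Let $\gamma<\beta<d+\gamma$ and $L=\infty$. Then $\theta_r/r^h$ has a nondegenerate law that is independent of $r$ and has a finite exponential moment. In particular $\mathbb E|\theta_r|^p=c_pr^{ph}$ for all $p>0$. At $\beta=d+\gamma$ the variance is infinite.

No ultraviolet cutoff is imposed on $f$, and adding one can only decrease the moments. Hence zero modes exploding at small scales never take over in this range.

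### 2.2. Lagrangian representation

We recall the meaning of the limit $\kappa\to0$. To remove the infinite sweeping velocity, we subtract from the modes with $|k|<1$ their value at the origin. This is a change of frame.

For $\eta\le1$, let $v^\eta$ contain the modes $|k|\le1/\eta$, and let $\kappa_\eta\propto\eta^\xi$ be the eddy diffusivity of the remaining ones. Let $K^\eta_{s,t}(x,\cdot)$ be the law, given $v$, of the particle
$$dX=v^\eta(X,dt)+\sqrt{2\kappa_\eta}\,dB,\qquad X_s=x.$$
This equation has smooth Lipschitz coefficients. For $\eta'<\eta$, the additional modes and the molecular noise add up, along the path, to a Brownian motion of diffusivity $\kappa_\eta$ independent of $v^\eta$, by Lévy's theorem. So $K^\eta$ is a bounded martingale as $\eta$ decreases. Its limit $K$ is the flow of kernels of [7] in the moving frame, and $K^\eta=\mathbb E[K\,|\,v^\eta]$.

For a signed measure $\mu$ we write $\mu_t=\mu K_{0,t}$, and $\|\cdot\|$ denotes the $L^2(\mathbb R^d)$ norm. We use three standard properties [3,7,22].

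**(P1)** The $K_{s,t}$ are Markov kernels preserving Lebesgue measure. They compose, and have stationary independent increments. Particle positions have moments of all orders. For a function $\mu$, Jensen's inequality gives $(\mu_t)^2\le(\mu^2)_t$, and the $L^1$ and $L^2$ norms of $\mu_t$ do not increase.

**(P2)** Relative positions of particles depend only on velocity increments. Hence, up to a time-dependent translation, the law of the flow is invariant under isometries and under $z\to\lambda z$, $t\to\lambda^\gamma t$.

**(P3)** In suitable time units, the separation $\rho_t$ of two particles has radial generator $\gamma^{-2}r^{1-d}\partial_r r^{d-1+\xi}\partial_r$, with no sticking at the origin. Equivalently, $2|\rho_t|^\gamma$ is a squared Bessel process of dimension $2d/\gamma$.

Let $p_t(z)=c\,t^{-d/\gamma}e^{-|z|^\gamma/t}$ be Richardson's probability density. For $n>0$ and $0<n'<d$, (P3) gives
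$$
\begin{gathered}
\mathbb E|\rho_t|^\gamma=|\rho_0|^\gamma+td/\gamma,\qquad
\mathbb E|\rho_t|^n\le C(|\rho_0|^n+t^{n/\gamma}),\\
\mathbb E|\rho_t|^{-n'}\le Ct^{-n'/\gamma},\qquad
\mathbb E\,p_s(\rho_t)=p_{s+t}(\rho_0).
\end{gathered}\tag{6}
$$

The stationary scalar is the forcing integrated along backward trajectories, which have the same law as forward ones. Given $v$, the variable $\int\theta\,d\mu$ is therefore centred Gaussian. Up to a normalisation, its variance is
$$V=\int_0^\infty Q(\mu_t)\,dt,\qquad Q(\mu)=\int F(k)|\hat\mu(k)|^2dk. \tag{7}$$
For increments, $\mu=\delta_x-\delta_y$ and $S_p=c_p\,\mathbb EV^{p/2}$.

## 3. Evolution of Lagrangian clouds

### 3.1. Basic estimates

For $\mu$ of zero total mass define
$$M(\mu)=\int\frac{|\hat\mu(k)|^2}{|k|^{d+\gamma}}\,dk=-c\iint|z-z'|^\gamma\,\mu(dz)\mu(dz').$$
By the first relation in (6), $M(\mu_t)$ is a nonnegative martingale. This is the two-particle statistical conservation law of [22].

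We also need a stronger quantity. For $a>d+2$, let $\mathcal E_a$ be the Hilbert space of zero-mean functions with $\int(1+|z|^a)\mu^2<\infty$, and put
$$\Phi(\mu)=\Phi_a(\mu)=\|\mu\|^2+y(\mu),\qquad y(\mu)=\min_Z\int|z-Z|^a\mu(z)^2dz .$$
We call $\mu$ *centred* if the minimum is attained at $Z=0$. Since $|\hat\mu(k)|^2\le C\min(1,|k|^2)\Phi(\mu)$, we have $M\le C\Phi$. More precisely, for $R\ge1$,
$$M(\mu)\le\int_{1/R<|k|<R}\frac{|\hat\mu|^2}{|k|^{d+\gamma}}\,dk+CR^{-\xi}\Phi(\mu). \tag{8}$$
Closed balls of $\mathcal E_a$ are compact in the norm $M^{1/2}$, by weak compactness and dominated convergence. We call $\mu$ *good* if $\Phi(\mu)\le\Gamma M(\mu)$, where $\Gamma$ is a constant to be chosen.

Write $\hat p_t(k)=G(t^{1/\gamma}k)$. The function $G$ is proportional to an isotropic $\gamma$-stable density. It is smooth, radially decreasing and comparable to $(1+|k|)^{-d-\gamma}$ [23]. The last relation in (6), with $s\to0$, gives
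$$
\mathbb E\|\mu_t\|^2=\int G(t^{1/\gamma}k)|\hat\mu|^2\frac{dk}{(2\pi)^d}
\le C\min\Big\{t^{-d/\gamma}\|\mu\|_{1}^2,\ t^{-1-d/\gamma}M(\mu)\Big\}, \tag{9}
$$
where $\|\mu\|_1$ is the total variation.

For $\ell\ge1$ we introduce the rescaled state
$$\mu^{(\ell)}(z)=\ell^{d+\gamma/2}\mu_{\ell^\gamma-1}(\ell z).$$
The rescaling leaves $M$ unchanged. By (P1) and (P2), $\mu^{(\ell)}$ is, modulo translations, a homogeneous Markov process in $\log\ell$. For a random variable $X\ge0$ we write $|X|_q=(\mathbb EX^q)^{1/q}$.

**Lemma 1.** Let $q>0$ and $\mu\in\mathcal E_a$. Then $|\Phi(\mu_t)|_q\le C_T\Phi(\mu)$ for $t\le T$. For $\ell^\gamma\ge2$,
$$|\Phi(\mu^{(\ell)})|_q\le C\ell^{-(a-d-\gamma)}\Phi(\mu)+C_\ell M(\mu), \tag{10}$$
with $C$ independent of $\ell$. If instead $\mu=\delta_x-\delta_y$, then $\Phi(\mu_1)$ has moments of all orders.

Inequality (10) is of Lasota–Yorke type [24].

*Proof.* We may take $q\ge1$. Release a particle at the optimal centre $Z$ and use its position as a trial centre at time $t$. By (P1),
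$$y(\mu_t)\le\int\mu(z)^2\,\mathbb E\big[|\rho_t|^a\,\big|\,v\big]\,dz,$$
where $\rho$ is the separation of particles released at $z$ and $Z$. Minkowski's inequality and (6) give
$$|y(\mu_t)|_q\le C\big(y(\mu)+t^{a/\gamma}\|\mu\|^2\big).$$
This proves the first claim. Applying it from time $1$ onwards gives
$$|\Phi(\mu^{(\ell)})|_q\le C\ell^{d+\gamma-a}\Phi(\mu)+C\ell^{d+\gamma}\big|\|\mu_1\|^2\big|_q .$$
By (P1) and (9), $\big|\|\mu_1\|^2\big|_q\le C\Phi(\mu)^{1-1/q}M(\mu)^{1/q}$. Young's inequality now yields (10).

For $\mu=\delta_x-\delta_y$, monotonicity of the norm and the conditional form of (9) give
$$\mathbb E\|\mu_1\|^{2n}\le\mathbb E\prod_{j=1}^n\|\mu_{j/n}\|^2\le(Cn^{d/\gamma})^n .$$
Write $\mu=\mu'+\mu''$, where $\mu'$ is $\mu$ mollified at scale $\varepsilon$. Then $M(\mu'')\le C\varepsilon^\gamma$ and $\|\mu'\|^2\le C\varepsilon^{-d}$. By (9) and (P1), for every $n$,
$$\mathbb E\int_{|z|>R}\mu_1^2\le C\varepsilon^\gamma+C_n\varepsilon^{-d}R^{-n}.$$
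Optimising in $\varepsilon$ shows that $\mathbb E\int|z|^n\mu_1^2<\infty$ for every $n$. We conclude by Cauchy–Schwarz from
$$\Phi(\mu_1)^q\le\|\mu_1\|^{2q-1}\Big(\int(1+|z|^a)^{2q}\mu_1^2\Big)^{1/2}.\qquad\square$$

The next lemma says that the flow cannot hide a nonzero state from a given observable.

**Lemma 2.** Let $g$ be smooth and nonconstant, with $g,\nabla g,\nabla^2g=O(1+|z|^n)$. Let $\nu\in\mathcal E_a$ with $a>2n+d+4$. Suppose that for every isometry $O$ and almost every $s\in[0,1]$ we have $\int\nu_s\,g\circ O=0$ almost surely. Then $\nu=0$.

*Proof.* Put $\tilde g=g\circ O$. Conditioning on $v^\eta$ gives the same identity for the smooth flow, and the condition on $a$ justifies Itô's formula. The continuous semimartingale $\int\nu^\eta_s\tilde g$ vanishes. Hence so does its covariation with the component of $v^\eta$ along any divergence-free Schwartz field $u$ with spectrum in $|k|\le1/\eta$.

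At $s=0$ this says that $\int\nu\,(u-u_0)\cdot\nabla\tilde g=0$, where the constant $u_0$ comes from the frame. The term in $u_0$ vanishes, as one sees by differentiating $\int\nu\tilde g=0$ with respect to translations. Since $\eta$ is arbitrary, $\nu\nabla\tilde g$ is curl-free, that is, $\nabla\nu\wedge\nabla\tilde g=0$.

Near any given point, two suitable choices of $O$ give linearly independent fields $\nabla\tilde g$. Thus $\nabla\nu=0$, and $\nu=0$. $\square$

### 3.2. Growth of moments across scales

**Proposition 3.** For each $q>0$ there is a real number $\Lambda(q)$ with the following property. For all large enough $a$, all $\Gamma$ and all $\ell\ge1$,
$$\mathbb E\,\Phi(\mu^{(\ell)})^q\le C\ell^{\Lambda(q)}\Phi(\mu)^q\qquad\text{for all }\mu\in\mathcal E_a, \tag{11}$$
$$\mathbb E\,M(\mu^{(\ell)})^q\ge c_\Gamma\,\ell^{\Lambda(q)}M(\mu)^q\qquad\text{for good }\mu. \tag{12}$$

*Proof.* Put $m_t(\mu)=\mathbb EM(\mu_t)^q$ and $\omega=\min(1,2q)$. The functional $m_t^{\omega/2q}$ is subadditive and homogeneous of degree $\omega$. Since $M$ is a martingale, $m_t$ is nondecreasing in $t$ for $q\ge1$ and nonincreasing for $q\le1$.

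Call *atom* a zero-mean function with $\|\mu\|\le1$ supported in a ball of radius $d$. Let $H(t)$ be the supremum of $m_t$ over atoms.

*Step 1: reduction to atoms.* Set $a_0=2d+2d/\omega+1$, and let $\mu$ be centred with $\Phi_{a_0}(\mu)\le1$. Let $c_j$ be its integral over the unit cube $I_j$, $j\in\mathbb Z^d$. Join each $j\neq0$ to a neighbour $j'$ closer to the origin. Let $\sigma_j$ be the sum of the $c_i$ over $j$ and its descendants in this tree. Then
$$\mu=\sum_j(\mu-c_j)\mathbf 1_{I_j}+\sum_{j\ne0}\sigma_j(\mathbf 1_{I_j}-\mathbf 1_{I_{j'}}).$$
Each term is an atom multiplied by at most $C(1+|j|)^{d-a_0/2}$. These coefficients are summable to the power $\omega$, so
$$m_t(\mu)\le CH(t)\,\Phi_{a_0}(\mu)^q. \tag{13}$$
Applying (13) to dilated atoms and using (P2), we get $H(2t)\asymp H(t)$. Hence there is $A$ such that $H(t)\le C\ell^{Aq}H(\ell^\gamma t)$ for $\ell\ge1$. We now take any $a>\max(a_0+d+4,\ A+d+\gamma)$.

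*Step 2: continuity in the weak norm.* Put $\alpha=1-a_0/a$ and $\delta=\min(\alpha q,1/2)$. Hölder's inequality gives $\Phi_{a_0}\le C\|\cdot\|^{2\alpha}\Phi^{1-\alpha}$. For $t\ge2$ we use $m_t(\mu)=\mathbb E\,m_{t-1}(\mu_1)$, together with (13), (9) and Lemma 1. This gives
$$m_t(\mu)\le CH(t)\,\mathbb E\big[\|\mu_1\|^{2\alpha q}\Phi(\mu_1)^{(1-\alpha)q}\big]\le CH(t)\,M(\mu)^\delta\,\Phi(\mu)^{q-\delta}. \tag{14}$$
So the functionals $m_t/H(t)$ are equicontinuous in the norm $M^{1/2}$ on balls of $\mathcal E_a$.

*Step 3: all good states grow at the maximal rate.* We claim that
$$m_t(\nu)\ge c_\Gamma H(t)M(\nu)^q\qquad\text{for good }\nu . \tag{15}$$
For bounded $t$ this follows from Hölder's inequality, because $\mathbb EM(\nu_t)=M(\nu)$ and $\mathbb EM(\nu_t)^2\le CM(\nu)^2$. If (15) fails, compactness and (14) therefore give $0\ne\nu\in\mathcal E_a$ and $t_j\to\infty$ with $m_{t_j}(\nu)/H(t_j)\to0$.

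Let $t_j'=t_j-1$ if $q\ge1$, and $t'_j=t_j$ otherwise. Then $m_{t_j'+s}(\nu)\le m_{t_j}(\nu)$ for $0\le s\le1$. By (13) and separability, a subsequence of $m_{t'_j}/H(t_j')$ converges pointwise on $\mathcal E_{a_0}$ to a functional $m_\infty$. The zero set $\mathcal N$ of $m_\infty$ is a closed subspace invariant under isometries. By the Markov property and Fatou's lemma, $\nu_s\in\mathcal N$ almost surely for each $s\in[0,1]$.

If $\mathcal N\ne\mathcal E_{a_0}$, some nonconstant $g$ with $\int g^2/(1+|z|^{a_0})<\infty$ annihilates $\mathcal N$. After mollification, $g$ satisfies the hypotheses of Lemma 2 with $n=a_0/2$, which is impossible since $\nu\neq0$. So $m_\infty\equiv0$.

On the other hand, by (14) the convergence is uniform on the compact set of atoms supported in $|z|\le d$. The supremum of $m_{t'_j}/H(t'_j)$ on this set is $1$. This contradiction proves (15).

*Step 4: the strong norm.* Let $\Phi(\mu)\le1$, and put $g_n=\mathbb E\Phi(\mu^{(b^n)})^q/H(b^{n\gamma})$. From (10) and (13),
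$$g_{n+1}\le Cb^{(A+d+\gamma-a)q}g_n+C_b .$$
For large $b$ the first coefficient is below $1/2$, so $g_n$ is bounded. Lemma 1 covers intermediate scales, and we obtain
$$\mathbb E\Phi(\mu^{(\ell)})^q\le CH(\ell^\gamma)\Phi(\mu)^q. \tag{16}$$

*Step 5: multiplicativity.* For $t=\ell^\gamma\ge2$ and $t'\ge2$ we have $m_{tt'-1}(\mu)=\mathbb E\,m_{t'-1}(\mu^{(\ell)})$. With (13) and (16), this gives $H(tt')\le CH(t)H(t')$.

Conversely, fix a nonzero atom $\mu$. By (15) and (16), for large $\Gamma$,
$$\mathbb E\big[M(\mu^{(\ell)})^q;\ \mu^{(\ell)}\text{ good}\big]\ge(c-C\Gamma^{-q})H(t)\ge c'H(t). \tag{17}$$
Applying (15) to $\mu^{(\ell)}$ gives $H(tt')\ge cH(t)H(t')$. By Fekete's lemma, $H(t)\asymp t^{\Lambda(q)/\gamma}$ for $t\geq 1$ and some real $\Lambda(q)$, which does not depend on $a$. Now (15) and (16) become (12) and (11). $\square$

Each argument below uses finitely many orders $q$ in Proposition 3, and we take $a$ large enough for all of them.

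### 3.3. Properties of the growth exponent

**Proposition 4.** The function $\Lambda$ is convex, $\Lambda(q)/q$ is nondecreasing, and $\Lambda(1)=0$. Moreover:

(a) $\Lambda(q)\le\gamma q$ for $q>0$, and $\Lambda(q)\ge\gamma q-C\log(2+q)$ for $q\ge1$;

(b) $\Lambda(1/2)<0$;

(c) $\Lambda(q)\ge-\xi q$ if $q\ge1/2$ or $d\ge3$.

*Proof.* For a fixed nonzero atom, $\mathbb EM(\mu_t)^q\asymp t^{\Lambda(q)/\gamma}$. The first assertions follow from Hölder's inequality and the martingale property. The upper bound in (a) follows from (6) and $M(\mu_t)\le c\iint|z-z'|^\gamma|\mu|_t(dz)|\mu|_t(dz')$.

*Lower bound in (a).* We tilt the velocity so that it pulls two clouds apart faster than they mix. The idea is close to the instanton of [25].

Choose a divergence-free Schwartz field $u$ with bounded spectrum and three properties. It vanishes at the origin. It is equivariant under the reflection $z_1\to-z_1$. It is within $1/16$ of $e_1$ at all points within distance $1/2$ of the segment $[e_1,2e_1]$. A symmetric compactly supported field convolved with a narrow band-limited kernel will do. Fix $\eta$ so that the spectrum of $u$ lies in $|k|\le1/\eta$.

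Let $Z_t$ be a particle released at the origin, and let $\tau$ be small. During successive intervals of length $\tau2^{j\gamma}$, $j=0,\dots,n-1$, add to $v^\eta$ the drift
$$\tau^{-1}2^{j(1-\gamma)}\,u\big(2^{-j}(z-Z_t)\big).$$
By scaling, each interval contributes $C/\tau$ to the squared Cameron–Martin norm. So the Girsanov density $D$ satisfies
$$|D|_{p'}=\exp\frac{Cn}{\tau(p-1)},\qquad \frac1p+\frac1{p'}=1 .$$
The total time $t_n$ is at most $2^{n\gamma}$.

Under the tilted law, let $\rho_t$ be the position relative to $Z_t$ of a particle released at $e_1$. Consider the $j$th interval, in units of length $2^j$ and time $2^{j\gamma}$. There $\rho$ has drift $u/\tau$ and a diffusion matrix bounded by $C(1+|\rho|^\xi)$, uniformly in $j$.

Suppose $\rho$ starts within $1/4$ of $e_1$ and its martingale part stays below $1/8$. Then it remains in $z_1>0$ and ends within $1/2$ of $2e_1$, which is the starting condition for the next interval. By the exponential martingale inequality, this has probability at least $1-Ce^{-c/\tau}$.

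Let $g$ be smooth, compactly supported, odd in $z_1$, nonnegative for $z_1>0$, and at least $1$ within $1/4$ of $e_1$. By reflection symmetry, paths that hit $z_1=0$ contribute nothing to the mean of $g(2^{-n}\rho_{t_n})$. A particle released at $-e_1$ gives the opposite mean. So, for $\mu=\delta_{e_1}-\delta_{-e_1}$,
$$2(1-Ce^{-c/\tau})^n\le\mathbb E\Big[D\int g\big(2^{-n}(z-Z_{t_n})\big)\mu^\eta_{t_n}(dz)\Big]\le C2^{-n\gamma/2}\,|D|_{p'}\,\big|M(\mu_{t_n})^{1/2}\big|_p .$$
The last step uses Cauchy–Schwarz in Fourier space, Hölder's inequality, and Jensen's inequality to remove $\eta$.

Take $p=2q$. By Lemma 1 and (11), $\mathbb EM(\mu_{t_n})^q\le C2^{n\Lambda(q)}$. Letting $n\to\infty$, we find
$$\Lambda(q)\ge\gamma q-Cqe^{-c/\tau}-C/\tau .$$
The choice $1/\tau=C'\log(2+q)$ proves (a).

*Proof of (b).* We have $\Lambda(1/2)\le0$. Suppose that equality holds. Let $M_\infty(\nu)$ be the limit of the martingale $M(\nu_t)$, and put
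$$\Delta(\nu)=\mathbb E\big|M_\infty(\nu)^{1/2}-M(\nu)^{1/2}\big| .$$
By Fatou's lemma, $|\Delta(\nu)-\Delta(\nu')|\le2M(\nu-\nu')^{1/2}$.

For a fixed nonzero atom $\mu$, martingale convergence gives $\mathbb E\Delta(\mu^{(\ell)})\to0$. Also $\mathbb EM(\mu^{(\ell)})^{1/2}\ge c$ and $\mathbb E\Phi(\mu^{(\ell)})\le C$. So, for suitable $\varepsilon$ and $\Gamma$, the state $\mu^{(\ell)}$ is good with $M\ge\varepsilon$, with probability bounded below.

Hence there are good states with $M=1$ and arbitrarily small $\Delta$. By compactness, some $\nu\in\mathcal E_a$ has $M_\infty(\nu)=M(\nu)=1$ almost surely. Fatou's lemma then gives $M(\nu_t)\ge1$, and so $M(\nu_t)=1$ for all $t$. By (12), this contradicts the positivity of $\Lambda(q)$ for large $q$, proved in (a).

*Proof of (c).* At fixed $\eta$, the dipole moment $\Pi_t=\int z\,\mu_t^\eta(dz)$ is a martingale. Its covariance rate $\Sigma$ is a positive mixture of the projectors $I-\hat k\otimes\hat k$. So the eigenvalues of $\Sigma$ are at most $\operatorname{tr}\Sigma/(d-1)$.

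By Itô's formula, $(|\Pi_t|^2+\varepsilon)^q$ is a submartingale whenever $2(1-q)\le d-1$. Letting $\varepsilon,\eta\to0$ gives $\mathbb E|\Pi_t|^{2q}\ge|\Pi_0|^{2q}$. Since $|\Pi_{\ell^\gamma-1}|^2\le C\ell^\xi\Phi(\mu^{(\ell)})$, the claim follows from (11) applied to an atom with $\Pi_0\neq0$. $\square$

We now define
$$\zeta_p=\frac{p\gamma}{2}-\max\{\Lambda(p/2),\,-p\}. \tag{18}$$
This function is concave and nonnegative, hence nondecreasing. It satisfies $\zeta_{0+}=0$, $\zeta_2=\gamma$, $\zeta_1>\gamma/2$ and $\zeta_p\le C\log(2+p)$. Also
$$\beta_*=\max\Big\{-2,\ \lim_{q\to0}\Lambda(q)/q\Big\},$$
so (b) and (c) give the stated bounds on $\beta_*$.

For $\beta_*<\beta<\gamma$, the concave function $\zeta_p-ph$ is positive near $0$ and negative at infinity. It therefore has a single positive zero $p_c$, which is continuous and increasing in $\beta$. The value $p_c(0)=2$ and the bounds (4) follow from the properties just listed. With $q_c=p_c/2$, the difference $\Lambda(q)-\beta q$ is negative, zero or positive according as $q<q_c$, $q=q_c$ or $q>q_c$.

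## 4. Forced systems

### 4.1. Structure functions

Let $-2<\beta<\gamma$. By (P2), $V(r,L)$ has the law of $r^{2h}V(1,L/r)$. We therefore set $r=1$ and take $L$ large, possibly infinite.

Fix $b$ with $b^\gamma\ge2$. Put $\ell_n=b^n$ and $\nu_n=(\mu_1)^{(\ell_n)}$, where $\mu=\delta_x-\delta_y$. Let $\mathcal F_n$ be the history up to time $\ell_n^\gamma$. Split the integral (7) as
$$V=V_{\rm in}+\sum_{n\ge0}V_n,$$
where $V_{\rm in}$ comes from $t\le1$ and $V_n$ from $\ell_n^\gamma\le t\le\ell_{n+1}^\gamma$.

We use Khasminskii's lemma [26]. If $X_t\ge0$ is adapted and $\mathbb E[\int_s^\infty X_t\,dt\mid\text{history up to }s]\le C$ for all $s$, then $\mathbb E(\int_0^\infty X_t\,dt)^n\le n!\,C^n$.

The term $V_{\rm in}$ has all moments bounded uniformly in $L$. Indeed, the modes $|k|<1$ contribute at most $C(\int|z|\,|\mu_t|(dz))^2$ to $Q(\mu_t)$, because $\beta>-2$. The other modes contribute at most $C\iint|z-z'|^{-\beta'}|\mu_t|(dz)|\mu_t|(dz')$, with $\beta'=\max(\beta,\gamma/2)$. Since $\beta'<\gamma$, (6) shows that Khasminskii's lemma applies on $[0,1]$.

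By scaling, $V_n$ is $\ell_n^{-\beta}$ times the integral (7) over $[0,b^\gamma-1]$, started from $\nu_n$, with $L$ replaced by $L/\ell_n$. For that forcing, $Q\le C\min(1,L/\ell_n)^{d-\beta}\,\Phi$. Define
$$Y_n=w_n\Phi(\nu_n),\qquad w_n=\ell_n^{-\beta}\min(1,L/\ell_n)^{d-\beta}.$$
Lemma 1 then gives
$$\mathbb E[V_n^q\,|\,\mathcal F_n]\le C_qY_n^q\qquad\text{for all }q>0. \tag{19}$$

For the converse, let $\nu_n$ be good. During the next block the mean of $M$ is conserved, while the mean of $\Phi$ stays below $C\Gamma M(\nu_n)$. Choose $R=R(\Gamma)$ so that the last term in (8) is at most $M(\nu_n)/2$ on average. If $\ell_n\le L/R$, the window in (8) is forced, and so $\mathbb E[V_n|\mathcal F_n]\ge cY_n$. The Paley–Zygmund inequality and (19) give
$$\mathbb P(V_n\ge cY_n\,|\,\mathcal F_n)\ge c\qquad\text{if $\nu_n$ is good and }\ell_n\le L/R. \tag{20}$$

By Lemma 1, $\Phi(\nu_0)$ has all moments. Also $\mathbb EM(\nu_0)>0$. Proposition 3 and the argument of (17) therefore give, for large $\Gamma$,
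$$\mathbb E[Y_{n+m}^q\,|\,\mathcal F_n]\le Cb^{m(\Lambda(q)-\beta q)}Y_n^q, \tag{21}$$
$$\mathbb EY_n^q\asymp\mathbb E[Y_n^q;\ \nu_n\text{ good}]\asymp w_n^q\,\ell_n^{\Lambda(q)}. \tag{22}$$

We sum (19) using the triangle inequality for $|\cdot|_q^{\min(1,q)}$. The terms with $\ell_n>L$ decrease geometrically, since $\Lambda(q)/q\le\gamma<d$. There are two noncritical cases.

- If $\Lambda(q)<\beta q$, the sum is bounded. As $V$ increases with $L$, we get $\mathbb EV^q\asymp1$.
- If $\Lambda(q)>\beta q$, the sum is dominated by $\ell_n\approx L$. The last block allowed in (20) gives a matching lower bound, so $\mathbb EV^q\asymp L^{\Lambda(q)-\beta q}$.

In the second case $\Lambda(q)-\beta q=ph-\zeta_p$, with $p=2q$. This proves part (i) of Theorem 1, and (3) for $p\ne p_c$.

For a large-scale forcing the same computation gives (19) with $w_n=\min\{(\ell_n/L)^2,(L/\ell_n)^d\}$, and $|V_{\rm in}|_q\le CL^{-2}$. Hence $\mathbb EV^q\le L^{\max\{\Lambda(q),-2q\}+o(1)}$. Two lower bounds match this.

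First, $L^2Q(\mu_t)\to c|\int z\,\mu_t(dz)|^2$ as $L\to\infty$, and the dipole moment has mean $x-y\neq0$. Fatou's lemma gives $\mathbb EV^q\ge cL^{-2q}$.

Second, consider the quadratic form $\nu\mapsto\mathbb E\int_0^1\!\int\chi|\hat\nu_s|^2\,dk\,ds$. It is continuous in the norm $M^{1/2}$. It is positive for $\nu\neq0$, by Lemma 2 with $\hat g$ supported where $\chi>0$. By compactness it is at least $cM(\nu)$ on good states. So (20) holds for the block starting at time $L^\gamma$, and $\mathbb EV^q\ge cL^{\Lambda(q)}$.

This identifies (18) as the exponent of every large-scale forcing.

### 4.2. The critical order and the PDF

Let $\beta_*<\beta<\gamma$, and put $T_n=\sum_{m\ge n}V_m$. By (19) and (21),
$$\mathbb E[T_n^q\,|\,\mathcal F_n]\le CY_n^q\qquad\text{for }q<q_c, \tag{23}$$
uniformly in $L\le\infty$. In particular $V$ increases to an almost surely finite limit as $L\to\infty$. This is the convergence asserted in (iii).

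The next lemma shows that large values of $V$ are governed by the individual blocks. Its telescoping proof is in the spirit of [20].

**Lemma 5.** Let $0<q_1\le q_c\le q_2<q_c+1$, and put $\psi(y)=\min(y^{q_1},y^{q_2})$. Uniformly in $\lambda>0$ and $L$,
$$c\sum_{\ell_n\le L/R}\mathbb E[\psi(Y_n/\lambda);\ \nu_n\text{ good}]\le\mathbb E\psi(T_0/\lambda)\le C\sum_n\mathbb E\psi(Y_n/\lambda).$$

*Proof.* Write $\psi(T_0/\lambda)$ as the sum of the differences $\psi(T_n/\lambda)-\psi(T_{n+1}/\lambda)$. The logarithmic derivative of $\psi$ lies between $q_1$ and $q_2$. So each difference is comparable to $\psi(T_n/\lambda)V_n/T_n$.

Put $x=T_n/Y_n$ and $x'=V_n/Y_n\le x$. The difference is at most
$$C\psi(Y_n/\lambda)\,x'\,(x^{q_1-1}+x^{q_2-1}).$$
If $q_i\le1$, then $x'x^{q_i-1}\le x'^{\,q_i}$, which is controlled by (19). If $q_i>1$, we use Hölder's inequality with (19) and (23), which is possible because $q_i-1<q_c$. This gives the upper bound.

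For the lower bound, let $\nu_n$ be good and $\ell_n\le L/R$. By (20), (23) and Markov's inequality, the event $cY_n\le V_n\le T_n\le C'Y_n$ has conditional probability bounded below. On it the difference is at least $c\psi(Y_n/\lambda)$. $\square$

Taking $q_1=q_2=q_c$ and using (22), we obtain $\mathbb EV^{q_c}\asymp\log L$. This completes the proof of (3).

For the tails, set $L=\infty$ and take $q_1<q_c<q_2<q_c+1$. Define
$$U(\lambda)=\sum_n\mathbb E\psi(Y_n/\lambda),$$
and let $U_g$ be the same sum restricted to good states. Both are finite, because $\psi(y)\le y^{q_1}$. We show in three steps that both are comparable to $\lambda^{-q_c}$ for large $\lambda$.

*Upper bound on $U_g$.* Let $\sigma$ be the first $n$ such that $\nu_n$ is good and $Y_n>x$. By (22) and (12), for every $N$,
$$C\ge\mathbb EY_N^{q_c}\ge c\,\mathbb E[Y_\sigma^{q_c};\ \sigma\le N].$$
Using (21) at order $q_1$ from time $\sigma$ onwards, we get
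$$\sum_n\mathbb P(\nu_n\text{ good},\ Y_n>x)\le C\,\mathbb E[(Y_\sigma/x)^{q_1};\ \sigma<\infty]\le Cx^{-q_c}.$$
Setting $x=\lambda y$ and integrating against $\psi'(y)\,dy$ gives $U_g\le C\lambda^{-q_c}$.

*Comparison of $U$ and $U_g$.* We have $a-d-\gamma>2>-\beta$. By (10), we can choose first $b$ and then $\Gamma$ so large that
$$\mathbb E[Y_{n+1}^{q_i}\,|\,\mathcal F_n]\le\tfrac12Y_n^{q_i},\qquad i=1,2,$$
whenever $\nu_n$ is not good. On good states the same holds with a constant $C$ in place of $1/2$. Therefore $U\le\mathbb E\psi(Y_0/\lambda)+\frac12U+CU_g$, and so
$$U_g\le U\le CU_g+C\lambda^{-q_2}.$$

*Lower bound on $U$.* Now let $\sigma$ be the first $n$ with $Y_n>\lambda$. By (21) and (22),
$$c\le\mathbb EY_N^{q_c}\le\lambda^{q_c-q_1}\mathbb EY_N^{q_1}+C\,\mathbb E[Y_\sigma^{q_c};\ \sigma\le N].$$
The first term on the right tends to zero as $N\to\infty$. For $n\ge1$,
$$\mathbb E[Y_n^{q_c};\ \sigma=n]\le\lambda^{q_c-q_2}\,\mathbb E[Y_n^{q_2};\ Y_{n-1}\le\lambda]\le C\lambda^{q_c}\,\mathbb E\psi(Y_{n-1}/\lambda).$$
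The term $n=0$ is $O(\lambda^{q_c-q_2})$. Summing gives $U\ge c\lambda^{-q_c}$ for large $\lambda$.

Lemma 5 now yields $\mathbb E\psi(T_0/\lambda)\asymp\lambda^{-q_c}$. In particular $\mathbb P(T_0>x)\le Cx^{-q_c}$ for all $x>0$. In the identity
$$\mathbb E\psi(T_0/\lambda)=\int_0^\infty\psi'(y)\,\mathbb P(T_0>\lambda y)\,dy,$$
the regions $y<\varepsilon$ and $y>1/\varepsilon$ therefore contribute at most $C\lambda^{-q_c}(\varepsilon^{q_2-q_c}+\varepsilon^{q_c-q_1})$. For small $\varepsilon$ it follows that $\mathbb P(T_0>\varepsilon\lambda)\ge c\lambda^{-q_c}$. Since $V_{\rm in}$ has all moments,
$$\mathbb P(V>\lambda)\asymp\lambda^{-q_c},\qquad\lambda\ge1 .$$

The increment is $\sqrt V$ times an independent standard Gaussian variable. So it exceeds $x\ge1$ with probability $\asymp x^{-p_c}$. Its PDF is a mixture of centred Gaussians and hence decreases with $|x|$. Comparing the probabilities of the intervals $[x/2,x]$ and $[x,Cx]$ with $P(x)$ gives (5). Theorem 1 is proved.

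### 4.3. Ultraviolet-dominated forcing

For Theorem 2 we take $\mu=\varphi$ in (7) and put $e(t)=\mathbb E\|\varphi_t\|^2$. The function $G$ is radially decreasing, with $G(0)-G(k)=O(|k|^2)$. By scaling, for $-\gamma<\beta<d+2$,
$$|k|^{\beta-d}=c\int_0^\infty\big[G(s^{1/\gamma}k)-G((2s)^{1/\gamma}k)\big]\,s^{(d-\beta)/\gamma}\,\frac{ds}{s},$$
with a nonnegative integrand. By (9), the mean of $\int G(s^{1/\gamma}k)|\hat\varphi_t|^2dk$ is $(2\pi)^de(t+s)$. Moreover,
$$\int_0^\infty[e(t+s)-e(t+2s)]\,dt=\int_s^{2s}e(t)\,dt .$$
Consequently
$$\mathbb EV=c\int_0^\infty t^{(d-\beta)/\gamma}e(t)\,dt. \tag{24}$$
Related balances for the mean of Sobolev norms were obtained in [9].

We have $0<e(t)\le\min(\|\varphi\|^2,\ Ct^{-d/\gamma}\|\varphi\|_1^2)$. So for $\gamma<\beta<d+\gamma$ the integral (24) is positive, and at most $C(\|\varphi\|^2+\|\varphi\|_1^2)$.

Neither norm increases along any realisation of the flow. The same bound therefore holds for the conditional mean of $\int_s^\infty Q(\varphi_t)\,dt$, at every time $s$. Khasminskii's lemma gives $\mathbb EV^n\le n!\,C^n$. Hence, at $r=1$,
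$$\mathbb Ee^{\varepsilon\theta_1}=\mathbb Ee^{\varepsilon^2V/2}<\infty$$
for small $\varepsilon$. The dependence on $r$ follows from (P2). At $\beta=d+\gamma$, the integral (24) diverges at $t=0$. This proves Theorem 2.

### 4.4. Other self-similar velocity fields

The simulations of [15] used a two-dimensional inverse cascade, which is neither Gaussian nor white in time. The selection rule for the exponents, though not the sharp form (3), needs only self-similarity.

**Proposition 6.** Let the backward kernels have any law satisfying (P2) with some $\gamma>0$. Suppose that, for a forcing on the octave $1\le|k|<2$, the structure function of order $p$ is bounded and equals $r^{\zeta_p+o(1)}$ as $r\to0$. Then, for the forcing (2) with $L=1$ and $\beta<\gamma$,
$$S_p(r)=r^{\min(\zeta_p,\,ph)+o(1)} .$$

*Proof.* Formula (7) still holds, and it is linear in $F$. So $V=\sum_{j\ge0}V^{[j]}$, where $V^{[j]}\ge0$ comes from the octave $2^j\le|k|<2^{j+1}$. By (P2), $V^{[j]}(r)$ has the law of $2^{-2hj}V^{[0]}(2^jr)$.

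With $q=p/2$, this gives, for every $\varepsilon>0$,
$$|V^{[j]}(r)|_q\le C_\varepsilon\,2^{-2hj}\min(1,2^jr)^{2\zeta_p/p-\varepsilon}.$$
Summing the powers $\min(1,q)$ of these terms proves the upper bound. For the lower bound, keep either the term $j=0$, or a term for which $2^jr$ lies in a fixed octave of small separations. $\square$

Under these hypotheses, the universality threshold is negative in any flow with $\zeta_p>p\gamma/2$ at some low order.

## 5. Conclusions

We have determined how a Kraichnan scalar responds to power-law stirring. The crossover from dimensional to universal anomalous scaling proposed in [15] holds for all $d\ge2$ and $0<\xi<2$. It occurs at a finite order, where the structure function carries exactly one logarithm.

Two features of that picture have to be revised. First, the sign of $\beta$ decides which mechanism controls the second moment, but not which controls typical fluctuations. Intermittency makes the typical increments produced by a large-scale source smaller than their root mean square. A forcing that is negligible in the energy budget can therefore still fix the low-order exponents. Second, the self-similar state selected by the forcing in the mixed regime is far from Gaussian: its PDF has algebraic tails.

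The second feature suggests a way to measure anomalous exponents. Since $\zeta_{p_c}=p_c(\gamma-\beta)/2$, the tail index at a single inertial scale gives one point of the curve $\zeta_p$, and varying $\beta$ moves this point along the curve.

Several questions remain. We have not computed $\zeta_p$ or the amplitudes in (3) and (5). Continuing the first-order formula of [6] to small $p$ suggests $\beta_*\simeq-2\xi/(d+2)$ for small $\xi$, but this is only heuristic. In $d=2$ we have not excluded $\beta_*=-2$. Finally, our arguments rely on linearity and prove nothing for Navier–Stokes turbulence. They do suggest testing, on low-order moments, whether the transition there also lies beyond the point where the energy input becomes dominated by large scales.
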